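# The Power of Two Choices Survives Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** When $m$ balls are inserted into $n$ bins with two random choices each, a maximum load of $m/n+\log_2\ln n+O(1)$ is achievable for every $m$. We prove that the same bound is achievable under any oblivious sequence of insertions and deletions with at most $m$ balls present. It holds with high probability at any given time, and no ball is ever moved. The best previous bound for heavy loads was $m/n+O(\log m)$. Our bound is optimal up to the additive constant, and we also obtain the optimal bounds for $d$ choices.

For adaptive deletions of bins, we prove that greedy two-choice allocation keeps the same additive gap while polynomially many bins remain. We also determine the recourse of the 2-split strategy beyond $n/2$ rounds, which was left open by Kaplan, Sapir and Stemmer.

## 1. Introduction

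The rule Greedy places each ball in the least loaded of $d$ random bins. Azar, Broder, Karlin and Upfal [1] proved that it has maximum load $\log_d\ln n+O(1)$ for $n$ balls. Berenbrink, Czumaj, Steger and Vöcking [2] proved that for any number $m$ of balls, the maximum load exceeds $m/n$ by only this amount. We ask whether this guarantee can be kept when balls or bins are deleted.

### 1.1 Deleting balls

We use the standard insertion/deletion model [5]. An oblivious adversary fixes an arbitrarily long sequence of insertions and deletions of specified balls, with at most $m$ balls present at a time. Each inserted ball receives $d$ fresh random choices and must be placed irrevocably in one of them.

The *overload* is the maximum load minus $m/n$. The baseline cannot be the current average, because deleting a random half of the balls creates single-choice fluctuations under any algorithm.

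| Reference | Overload | Conditions |
|---|---|---|
| Berenbrink et al. [2] | $\log_2\ln n+O(1)$ | no deletions |
| Cole et al. [3], Vöcking [4] | $O(\log\log n+m/n)$ | oblivious deletions |
| Bender et al. [6] | $O(\log\log n)+\tilde O(\sqrt{m/n})$ | oblivious deletions, three choices |
| Bansal and Kuszmaul [5] | $O(\log m)$ | oblivious deletions |
| Berenbrink et al. [7] | $\log_2\ln n+O(1)$ | random deletions |
| Bender et al. [8] | $O(1)$ | balls may be moved |
| **Theorem 1** | $\log_2\ln n+O(1)$ | **oblivious deletions** |

Bansal and Kuszmaul [5] showed that Greedy itself fails in this model: with four bins, its overload can be $\Omega(\sqrt m)$. Their algorithm's bound of $O(\log m)$ is optimal for constant $n$ if the failure probability must be $1/\mathrm{poly}(m)$. The classical guarantee, $\log\log n$ with high probability in $n$, remained open. To our knowledge, no overload bound independent of $m$ was known.

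Fix $d\ge2$. We treat two ways of drawing the choices.

* **Uniform.** The choices are independent uniform bins. Put $b=d$.
* **Partitioned** [4]. The bins form $d$ equal groups, and one uniform bin is drawn independently from each. Put $b=\phi_d^{\,d}$, where $\phi_d>1$ solves $x^d=1+x+\dots+x^{d-1}$.

**Theorem 1.** *There are constants $C,\gamma>0$, depending only on $d$, with the following property. For either scheme and all $m\ge1$, $n\ge2$, there is an algorithm that never moves a ball and that satisfies, for every request sequence, every time and every integer $j\ge0$,*
$$
\Pr\Big[\text{maximum load}\ \ge\ \frac mn+\log_b\ln n+C+j\Big]\ \le\ n^{-j/4}+e^{-\gamma\sqrt n-j/20}.
$$

So for each constant $c$, the overload is at most $\log_b\ln n+O(1)$ with probability $1-n^{-c}$. The same bound holds in expectation. For $m\ge n$, taking $j=O(\log m)$ recovers the bound $O(\log m)$ with high probability in $m$.

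The term $\log_b\ln n$ is optimal up to $O(1)$, even without deletions. For uniform choices, Greedy is optimal among online rules [1], and its overload is at least $\log_d\ln n-O(1)$ [1, 2]. For any way of sampling $d$ choices, Vöcking [4] proved the lower bound $\ln\ln n/(d\ln\phi_d)-O(1)$ already at $m=n$.

Like the basic algorithm of [5], ours knows $m$ and uses global load statistics. It performs $\mathrm{polylog}\,n$ arithmetic operations per request.

### 1.2 Deleting bins

In the game of Fine, Kaplan and Stemmer [9], an *adaptive* adversary sees the allocation and deletes one bin per round. The algorithm redistributes that bin's balls among the survivors. The *recourse* is the total number of redistributed balls.

Kaplan, Sapir and Stemmer [10] studied this game for $m=n$. They showed that when $r\le n/2$ bins remain, two-choice Greedy has maximum load $O(n/r+\log(n/r)\log\log n)$. We obtain an additive bound that also covers heavy loads.

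**Theorem 2.** *Fix $c>0$ and $0<\delta<1$. Place $m\ge n$ balls by two-choice Greedy, and redistribute the balls of each deleted bin one at a time by two-choice Greedy on the survivors. Against any adaptive adversary, with probability $1-O(m^{-c})$, the following hold at the end of every round, where $r$ is the number of remaining bins.*

1. *All loads are $m/r\pm O_c(\log m)$.*
2. *If $r\ge m^\delta$, the maximum load is at most $m/r+\log_2\ln r+O_{c,\delta}(1)$.*

The *2-split* strategy divides a deleted bin's balls as evenly as possible into two packets and sends each packet to an independent uniform survivor. Its recourse was posed as a question in [9]. It was shown in [10] to be $O(n)$ over $n/2$ rounds, and the case of $(1-o(1))n$ rounds was left open.

**Theorem 3.** *Fix $c>0$. Start with $n$ balls placed independently and uniformly in $n$ bins, and let $1\le r\le n/2$. Against any adaptive adversary, with probability $1-O(n^{-c})$, the recourse of 2-split until $r$ bins remain is $O_c(n\log(n/r))$.*

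This is optimal, since always deleting a fullest bin forces recourse at least $\sum_{r<k\le n}n/k$.

### 1.3 The idea behind Theorem 1

We keep a fixed set of tokens in the bins. Some carry balls and the others are placeholders. Their joint law is a Gibbs measure proportional to $e^{-H(\ell)}$, where $\ell$ is the vector of token counts.

A deletion leaves its token in place. An insertion takes a placeholder and resamples its bin from its conditional law given all other tokens. This heat-bath step preserves the measure. An oblivious adversary only chooses the order of the steps, so it cannot affect the law of the state.

Maintaining an invariant law is also the principle of the stone game in [5] and of insensitive routing in queueing theory [11]. The difficulty here is that $H$ must meet two conflicting requirements. It must be steep enough to give doubly exponential tails. Its conditional laws must also be realizable with $d$ random choices in *every* state, since a small failure probability would be multiplied by the unbounded number $m$ of balls.

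We take $H$ to be a minimum of energies whose slopes are capped at different values, with a fee for using a lower cap. If too many bins are high, paying the fee is cheaper, and the conditional law flattens enough to be realizable. In equilibrium, the fee is almost never paid.

## 2. Proof of Theorem 1

### 2.1 The energy

In the uniform scheme, put $\sigma_i=0$ for every bin $i$. In the partitioned scheme, number the groups $0,\dots,d-1$ and put $\sigma_i=g/d$ for $i$ in group $g$. In both schemes $b\ge2$. Define
$$
\kappa=\frac b{b-1}\le2,\qquad \eta=\frac1{10b},\qquad \varepsilon=\frac{\eta}{60d^2},\qquad \rho=e^{-1/20}.
$$
Note that $\rho/(1-\rho)<20$. Let $K$ be the least integer with $23\rho^K\le\varepsilon/2$. These constants depend only on $d$.

Put $h=\lceil m/n\rceil+40$. The *price* of adding a token to bin $i$ at load $k$ is
$$
a_i(k)=\begin{cases}0,&k<h+K,\\ \eta\, b^{\,k-h-K+\sigma_i},&k\ge h+K.\end{cases}
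$$

Let $T$ be the least multiple of $\eta$ with $T\ge\frac14\ln n$. A *cap* is a number $t\in\{0,\eta,2\eta,\dots,T\}$. Its *fee* is
$$
\lambda_t=\varepsilon n e^{-\kappa t}\quad(t<T),\qquad \lambda_T=0.
$$
For $\ell\in\mathbb Z_{\ge0}^n$, define
$$
V_{t,i}(k)=\frac{(k-h)^+}{10}+\sum_{j=0}^{k-1}\min\{a_i(j),t\},
$$
$$
H_t(\ell)=\lambda_t+\sum_iV_{t,i}(\ell_i),\qquad H(\ell)=\min_tH_t(\ell).
$$
Finally, with $e_i$ the $i$th unit vector, let
$$
p_i(\ell)=\frac{e^{-H(\ell+e_i)}}{\sum_j e^{-H(\ell+e_j)}}.
$$

### 2.2 Every conditional law is realizable

**Lemma 4.** *Let $t^*$ minimize $H_t(\ell)$. For every real $x\in[\eta,t^*]$,*
$$
N(x):=\#\{i:a_i(\ell_i)\ge bx\}\le\frac{n\,e^{-\kappa x}}{30d^2}.
$$

*Proof.* A counted bin has $a_i(\ell_i)\ge b\eta>a_i(h+K)$. Hence $\ell_i>h+K$ and $a_i(\ell_i-1)\ge x$.

Let $t$ be the cap in $(x-2\eta,x-\eta]$. Lowering the cap from $t^*$ to $t$ increases no term $V_{t,i}(\ell_i)$, and it saves at least $\eta$ in each counted bin. By minimality of $t^*$,
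$$
\eta N(x)\le\lambda_t-\lambda_{t^*}\le\varepsilon ne^{2\kappa\eta}e^{-\kappa x}\le2\varepsilon ne^{-\kappa x}.\qquad\blacksquare
$$

**Lemma 5.** *For every $\ell$, there is a randomized rule that selects one of the $d$ random choices so that the selected bin has law exactly $p(\ell)$.*

*Proof.* Write $p=p(\ell)$, and let $Q$ be the random tuple of choices. It suffices to prove
$$
\Pr[Q\subseteq S]\le p(S)\qquad\text{for all }S\subseteq[n].\tag{1}
$$
To see this, form a network with an arc of capacity $\Pr[Q=q]$ from the source to each tuple $q$, infinite arcs from $q$ to its entries, and an arc of capacity $p_i$ from each bin $i$ to the sink. By (1), every cut has capacity at least 1. A flow of value 1 therefore exists, and the way it splits at $q$ defines the rule.

*Weights.* Let $t^*$ minimize $H_t(\ell)$, and put
$$
w_i=e^{H(\ell)-H(\ell+e_i)},\qquad x_i=\min\{a_i(\ell_i),t^*\}.
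$$
The function $H$ is nondecreasing, and $H(\ell+e_i)\le H_{t^*}(\ell+e_i)\le H(\ell)+\frac1{10}+x_i$. Therefore
$$
e^{-1/10-x_i}\le w_i\le1,\qquad p_i=\frac{w_i}{\sum_jw_j}\ge\frac{w_i}n.\tag{2}
$$
Let $B=\{i:x_i>1/10\}$. Outside $B$ we have $w_i\ge e^{-1/5}>3/4$. If $B$ is nonempty then $t^*>\eta$, and Lemma 4 gives $|B|\le N(\eta)\le n/30$.

*Bins in $B$.* Call $\ell_i+\sigma_i$ the level of bin $i$. Let $g_i$ be the probability that $i$ is the choice of lowest level, with ties broken in any fixed way. We claim that
$$
g_i\le p_i\qquad(i\in B).\tag{3}
$$
If $i$ is the lowest choice, the other $d-1$ choices have levels at least $\ell_i+\sigma_i+\theta_j$, for $j=1,\dots,d-1$. In the uniform scheme $\theta_j=0$. In the partitioned scheme $\theta_j=j/d$, for the group that is cyclically $j$ places after the group of $i$. In both cases the definition of $b$ gives $\sum_jb^{\theta_j}=b-1$, that is,
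$$
\kappa\sum_{j=1}^{d-1}b^{\theta_j-1}=1.
$$
For $i\in B$, the $j$th other choice thus has price at least $b^{\theta_j}x_i$. Also $b^{\theta_j-1}x_i\in[\eta,t^*]$, so Lemma 4 applies. The expected number of occurrences of any given bin in $Q$ is $d/n$, and the choices are independent. Hence
$$
g_i\le\frac dn\prod_{j=1}^{d-1}\Big(\frac dn\,N(b^{\theta_j-1}x_i)\Big)\le\frac dn\,(30d)^{1-d}e^{-x_i}\le\frac{e^{-x_i}}{30n}.
$$
Together with (2), this proves (3).

*Small sets.* Let $s=|S|/n<1/10$. For $i\in S\setminus B$,
$$
\Pr[i\in Q\text{ and }Q\subseteq S]\le\frac dn(2s)^{d-1}\le\frac{2}{5n}\le p_i.
$$
In the partitioned scheme, the first inequality is AM–GM applied to the densities of $S$ in the other $d-1$ groups, whose sum is at most $ds$. If $Q\subseteq S$, its lowest choice lies in $S$. Summing over this choice, and using (3) on $S\cap B$, gives (1).

*Large sets.* If $s\ge1/10$, then $w(S)\ge\frac34(|S|-n/30)\ge|S|/2$. All weights are at most 1, so
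$$
p(S)\ge\frac{s/2}{s/2+1-s}=\frac s{2-s}\ge s^2\ge s^d\ge\Pr[Q\subseteq S].
$$
The last step again uses AM–GM in the partitioned scheme. $\blacksquare$

### 2.3 The algorithm

Put $z=h/\rho$ and $|\ell|=\sum_i\ell_i$. Define a probability measure on $\mathbb Z_{\ge0}^n$ by
$$
\nu(\ell)\ \propto\ \mathbf 1[\,|\ell|\ge m\,]\;e^{-H(\ell)}\prod_i\frac{z^{\ell_i}}{\ell_i!}.
$$

* **Initialization.** Sample $\ell\sim\nu$ and let $M=|\ell|$. Place tokens $1,\dots,M$ uniformly at random subject to having counts $\ell$. Let $X_s$ be the bin of token $s$. All tokens start free.
* **Deletion.** Remove the ball and mark its token free. The token stays in its bin.
* **Insertion.** Let $s$ be the free token of smallest index, and let $\ell^-$ count all other tokens, free or not. Use Lemma 5 to select one of the ball's choices with law $p(\ell^-)$. Put the ball there, move token $s$ there, and attach it to the ball.

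Tokens are only bookkeeping, and no ball ever moves. Since $M\ge m$, a free token exists at every insertion.

**Lemma 6.** *After any fixed sequence of requests, the vector of token counts has law $\nu$.*

*Proof.* There are $M!/\prod_i\ell_i!$ placements with counts $\ell$. So initially, conditionally on $M$, the vector $X\in[n]^M$ has law proportional to $e^{-H(\ell(X))}$. Under this law, the conditional law of $X_s$ given the other coordinates is $p(\ell^-)$.

The index $s$ used by an insertion is at most $m$ and is determined by the request sequence alone. The ball's choices are independent of the past. Each insertion therefore resamples a predetermined coordinate from its conditional law, which preserves the law of $(M,X)$. Deletions do not change $(M,X)$. $\blacksquare$

Every bin has at least as many tokens as balls. It remains to bound the maximum load under $\nu$.

### 2.4 The maximum load under $\nu$

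Define
$$
f_{t,i}(k)=z^{k-h}\,\frac{h!}{k!}\,e^{-V_{t,i}(k)},\qquad Z_{t,i}=\sum_{k\ge0}f_{t,i}(k).
$$
Then $f_{t,i}(h)=1$, so $Z_{t,i}\ge1$. Since $z=h/\rho$ and $e^{-1/10}=\rho^2$,
$$
f_{t,i}(k)\le\rho\, f_{t,i}(k+1)\qquad(k<h),\tag{4}
$$
$$
f_{t,i}(k+1)\le\rho\, e^{-\min\{a_i(k),t\}}f_{t,i}(k)\qquad(k\ge h).\tag{5}
$$
Let $P_t$ be the product measure with marginals $f_{t,i}/Z_{t,i}$.

**Comparison with product measures.** By (4), $P_T[\ell_i\le h-j]\le\rho^j$, so $\mathbb E_{P_T}(h-\ell_i)^+<20$. Since $nh\ge m+40n$, Markov's inequality gives $P_T[\,|\ell|\ge m\,]\ge1/2$.

The measure $\nu$ is proportional to
$$
\mathbf 1[\,|\ell|\ge m\,]\ \max_t\ e^{-\lambda_t}\prod_if_{t,i}(\ell_i).
$$
Taking $t=T$ shows that the total mass of this expression is at least $\frac12\prod_iZ_{T,i}$. Bounding the maximum by the sum, we get for every event $E$
$$
\nu(E)\le2\sum_tW_t\,P_t(E),\qquad W_t=e^{-\lambda_t}\prod_i\frac{Z_{t,i}}{Z_{T,i}}.\tag{6}
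$$
Here $W_T=1$.

**Lower caps have negligible weight.** Fix $t<T$ and a bin $i$. Let $k_0\ge h+K$ be the least $k$ with $a_i(k)>t$. Then $f_{t,i}(k)=f_{T,i}(k)$ for $k\le k_0$. For $k>k_0$,
$$
\sum_{j<k}\min\{a_i(j),t\}\ \ge\ t+\frac{a_i(k_0)-a_i(h+K)}{b-1}\ \ge\ \kappa t-\frac1{10}.
$$
By (5),
$$
Z_{t,i}-Z_{T,i}\le e^{1/10-\kappa t}\sum_{k>h+K}\rho^{k-h}\le23\rho^Ke^{-\kappa t}\le\frac{\lambda_t}{2n}.
$$
Since $Z_{T,i}\ge1$, $\kappa\le2$ and $t<\frac14\ln n$, it follows that
$$
W_t\le e^{-\lambda_t/2}\le e^{-\varepsilon\sqrt n/2}.\tag{7}
$$

**The tail.** Let
$$
h^*=h+K+\lceil\log_b(T/\eta)\rceil=\frac mn+\log_b\ln n+O_d(1).
$$
For $k\ge h^*$ we have $a_i(k)\ge T$. Using (5) and $\rho^K/(1-\rho)\le1$,
$$
P_t[\ell_i\ge h^*+j]\le\rho^je^{-tj}\qquad\text{for every cap }t.
$$
There are $T/\eta$ caps below $T$. So (6), (7) and a union bound over the bins give
$$
\nu\big[\max_i\ell_i\ge h^*+j\big]\le2n^{1-j/4}+\frac{2nT}{\eta}\,e^{-\varepsilon\sqrt n/2-j/20}.
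$$
The quantity $(2nT/\eta)e^{-\varepsilon\sqrt n/4}$ is bounded in terms of $d$. Increasing $j$ by a constant depending on $d$ therefore absorbs both prefactors. With Lemma 6, this proves Theorem 1 with $\gamma=\varepsilon/4$. $\blacksquare$

### 2.5 Implementation

The increments $H_t(\ell+e_i)-H_t(\ell)$ depend only on $t$, on $\sigma_i$, and on $\ell_i$ truncated to $[h-1,h^*]$. This divides the bins into $O(\log\log n)$ classes. The algorithm maintains the class sizes and the $O(\log n)$ values $H_t(\ell)$.

Given their classes, the choices are uniform within those classes. We may therefore merge each class into one node in the network of Lemma 5. The merged network has size $(\log\log n)^{O(d)}$, so each request takes $\mathrm{polylog}\,n$ arithmetic operations, apart from locating a free token. Keeping the free tokens among $1,\dots,m$ on a stack makes that step take constant time, and the proof of Lemma 6 is unchanged.

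To initialize, draw $t$ with probability proportional to $W_t$ and draw $\ell\sim P_t$. Accept with probability $\mathbf 1[\,|\ell|\ge m\,]\,e^{-H(\ell)}/\sum_{t'}e^{-H_{t'}(\ell)}$. This samples $\nu$, and by (7) it needs $O_d(1)$ trials in expectation.

## 3. Proof of Theorem 2

We combine an exponential potential, as in [12], with layered induction, as in [1, 2]. Our potential sums over *pairs* of bins, so deleting a bin only removes terms.

Assume $m$ is large. A *step* is either the throw of one ball or the removal of one bin. There are at most $2m^2$ steps. In a given state, let $k$ be the number of live bins and $\bar\ell$ their average load, not counting balls waiting to be thrown. For $0<\alpha\le1/32$, put
$$
G=\frac1{k^2}\sum_{i,j}e^{\alpha(\ell_i-\ell_j)}\ \ge 1.
$$
Write $G'$ for its value after the next step.

**Lemma 7.**

*(a) For a throw, $\mathbb E[G'/G]\le1+\alpha/(8k)$. If $G\ge16$, then $\mathbb E[G'/G]\le1-\alpha/(8k)$.*

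*(b) Removing a bin of load $\bar\ell+y$ gives $(k-1)^2G'\le k^2G-(k-1)e^{\alpha|y|}$.*

*Proof.* (a) Sort the loads in decreasing order. Up to relabelling equal loads, Greedy picks bin $j$ with probability $(2j-1)/k^2$. Let $\varphi_j\propto e^{\alpha\ell_j}$ and $\psi_j\propto e^{-\alpha\ell_j}$ be probability vectors. If bin $j$ is picked,
$$
G'/G=\big(1+(e^\alpha-1)\varphi_j\big)\big(1-(1-e^{-\alpha})\psi_j\big).\tag{8}
$$
This is at most $1+\alpha(\varphi_j-\psi_j)+\alpha^2(\varphi_j+\psi_j)$. For independent $I\sim\varphi$ and $J\sim\psi$, we get
$$
\mathbb E[G'/G]\le1-\frac{2\alpha}{k^2}\,\mathbb E[J-I]+\frac{\alpha}{8k}.
$$

By monotonicity, $\varphi$ is a mixture of uniform laws on prefixes $[1,u]$, and $\psi$ is a mixture of uniform laws on suffixes $[u',k]$. Put $o=u-u'+1$. Given $u,u'$, the mean of $J-I$ is $(k-o)/2\ge0$. This proves the first claim.

If $o\ge k/2$, then $I\ge J$ with conditional probability at least $1/8$. On the other hand,
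$$
\Pr[I\ge J]=\frac{\sum_{i\ge j}e^{\alpha(\ell_i-\ell_j)}}{k^2G}\le\frac1G.
$$
For $G\ge16$ we thus have $\Pr[o\ge k/2]\le1/2$, and so $\mathbb E[J-I]\ge k/8$. This proves the second claim.

(b) Removing bin $j$ removes the terms $\sum_{i\ne j}2\cosh(\alpha(\ell_i-\ell_j))$. By Jensen's inequality, their sum is at least $(k-1)e^{\alpha|y|}$. $\blacksquare$

**Step 1: the range is logarithmic.** Take $\alpha=1/32$. By Lemma 7, each step increases $k^2G$ by at most $2\alpha k\le m$ in expectation. So $\mathbb E[k^2G]\le3m^3$ at every step. By Markov's inequality and a union bound, with probability $1-O(m^{-c})$ we always have
$$
\max_i\ell_i-\min_i\ell_i\le R:=32(c+5)\ln m.
$$
This proves part 1.

For part 2, consider only states with $k\ge m^\delta$. From now on take $\alpha=\delta/(700(c+5))$, so that $e^{\alpha(R+1)}\le m^{\delta/20}$. Constants may depend on $c$ and $\delta$.

**Step 2: $G$ stays bounded.** For a throw made while the range is at most $R$, (8) shows that $\xi=G'/G-1$ satisfies $|\xi|\le m^{\delta/20}/k$. Define $D=-\alpha/(16k)$ if $G\ge16$, and $D=\alpha/(4k)$ otherwise.

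Let $\Lambda=m^{\delta/2}$. Then $|\Lambda\xi|\le1$ and $\Lambda\xi^2\le\alpha/(16k)$. Lemma 7(a) and the bound $e^x\le1+x+x^2$ for $|x|\le 1$ show that $e^{\Lambda(\xi-D)}$ has conditional mean at most 1. Apply Markov's inequality to the product of these factors over each of the $O(m^4)$ intervals of steps. Outside the failure event of Step 1 and an event of probability $O(m^4e^{-\Lambda})$, every interval satisfies
$$
\sum_{\text{throws}}\ln(G'/G)\le1+\sum_{\text{throws}}D.\tag{9}
$$
For a removal, Lemma 7(b) gives
$$
\ln(G'/G)\le\frac1k\Big(3-\frac{e^{\alpha|y|}}{2G}\Big).\tag{10}
$$

Choose a constant $\mu_0\ge96/\alpha$ such that $A=e^9\mu_0^3$ satisfies $e^{\alpha\mu_0/2}\ge6A$. We claim that $G\le A$ always.

Suppose not. Consider the first state with $G>A$ and the last earlier state with $G<16$, which exists because initially $G=1$. The step leaving that state raises $\ln G$ by at most 1. All subsequent steps in this interval start with $16\le G\le A$. Apply (9) and (10) to them, noting that every $D$ is now negative.

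* Consider a removal with $m/k\ge\mu_0$ whose $x=m/k+y$ throws all lie in the interval. Together with those throws, it contributes at most $\big(3-e^{\alpha|y|}/(2A)-\alpha x/16\big)/k$. This is nonpositive, because $x\ge\mu_0/2$ or $|y|\ge\mu_0/2$.
* The last removal, whose throws may be unfinished, contributes at most 1.
* Removals with $m/k<\mu_0$ contribute at most $\sum_{m/\mu_0<k\le m}3/k\le3+3\ln\mu_0$.

Hence $\ln G\le\ln16+6+3\ln\mu_0<\ln A$, a contradiction. By Jensen's inequality, we now always have
$$
\sum_ie^{\alpha(\ell_i-\bar\ell)}\le Ak.\tag{11}
$$

**Step 3: epochs are short.** A state belongs to *epoch* $v$ if the largest value of $\bar\ell$ so far has integer part $v$. A step belongs to the epoch of its starting state.

At the end of each round, $\bar\ell=m/k$ is at its running maximum. A removal changes $\bar\ell$ by $|y|/(k-1)\le1$ in absolute value, and throws increase it. So in epoch $v$ we have $v-1\le\bar\ell<v+1$.

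The running maximum is at most $m/k$, and it is at least $m/(k+1)$ if $k<n$. Putting $k_v=\min\{n,m/(v+1)\}$, we obtain
$$
k_v/2\le k\le2k_v\ \text{ in epoch }v,\qquad k_v\le k_{v-g}\le(g+1)k_v\ \text{ for }0\le g\le v.
$$

Let $N$ be the number of throws in epoch $v$. We claim that $N=O(k_v)$. The epoch has at most $2k_v$ removals, and its steps raise $\bar\ell$ by at most 3 in total. Hence
$$
N\le6k_v+8\sum_{\text{removals}}|y|.
$$
Summing (9) and (10) over the epoch, with $1\le G\le A$, gives
$$
\sum_{\text{removals}}e^{\alpha|y|}\le C_0(k_v+N)
$$
for a constant $C_0$. Since $|y|\le e^{\alpha|y|}/(16C_0)+O(1)$, these inequalities give $N\le N/2+O(k_v)$, as claimed.

**Step 4: layered induction.** Let $X_s$ count the throws so far that brought a bin to load at least $s$. Let $Y_s$ be the sum of the conditional probabilities of these events. Each throw adds to $Y_s$ the square of the fraction of live bins with load at least $s-1$.

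For $\theta>0$, the process $\exp(\theta X_s-(e^\theta-1)Y_s)$ is a supermartingale. By the maximal inequality, with probability $1-2m^{-c}$,
$$
\theta X_s\le(e^\theta-1)Y_s+(c+1)\ln m\tag{12}
$$
at all times, for all $s\ge1$ and both $\theta\in\{1,\frac\delta2\ln m\}$.

For $j\ge 0$, let $\mathcal P(j,\beta)$ be the following statement: in every state of every epoch $v$, and for every integer $i\ge0$, at most
$$
(\beta k_v+k_v^{0.1})\,e^{-\alpha i}
$$
bins have load at least $v+j+i$. By (11), $\mathcal P(j,2Ae^{\alpha(1-j)})$ holds for all $j$.

Assume $\mathcal P(j,\beta)$, and let $s=v+j+1+i$. Summing over the epochs $v-g$ and using Step 3, we have throughout epoch $v$
$$
\begin{aligned}
Y_s&\le\sum_{g\ge0}O\big((g+1)k_v\big)\,(\beta^2+k_v^{-1.8})\,e^{-2\alpha(i+g)}\\
&\le C_1(\beta^2k_v+k_v^{-0.8})\,e^{-2\alpha i},
\end{aligned}\tag{13}
$$
for a constant $C_1\ge1$.

At most $X_s$ bins have load at least $s$. By (12) with $\theta=1$,
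$$
X_s\le2C_1\beta^2k_ve^{-\alpha i}+O(\ln m).
$$
For $i\le R+1$, the last term is at most $k_v^{0.1}e^{-\alpha i}$, because $k_v\ge m^\delta/2$ and $e^{\alpha i}\le m^{\delta/20}$. For $i>R+1$, no bin has load at least $s$, by Step 1. Thus $\mathcal P(j,\beta)$ implies $\mathcal P(j+1,2C_1\beta^2)$.

Start from a constant $j$ at which $2C_1\beta\le1/e$. After $\lceil\log_2\ln m\rceil$ iterations we obtain $\mathcal P(j^*,1/m)$, where $j^*=\log_2\ln m+O(1)$.

For $s=v+j^*+1$, (13) now gives $Y_s\le m^{-\delta/2}$ throughout epoch $v$. By (12) with $\theta=\frac\delta2\ln m$, we get $X_s=O(1)$. The maximum load is therefore at most $s+O(1)$. When a round ends with $r\ge m^\delta$ bins, we have $v=\lfloor m/r\rfloor$ and $\log_2\ln m\le\log_2\ln r+\log_2(1/\delta)$. This proves part 2. $\blacksquare$

## 4. Proof of Theorem 3

Let $\Phi=\sum_i\ell_i\ln\ell_i\ge0$, with $0\ln0=0$. Initially $\mathbb E\Phi\le2n$, and changing the position of one ball changes $\Phi$ by $O(\log n)$. By McDiarmid's inequality, the initial value $\Phi_0$ is $O(n)$ with probability $1-O(n^{-c})$.

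Splitting $x\ge2$ balls into two packets, in ratio at most $2:1$, lowers $\Phi$ by at least $0.6x$. For every $x\geq 0$, the decrease is thus at least $0.6(x-1)$. Merging a packet of size $a$ into a bin of load $U$ raises $\Phi$ by
$$
a\ln(1+U/a)+U\ln(1+a/U)\le2\sqrt{aU}\le a/2+2U.
$$
Place the two packets one after the other, and let $S$ be the sum of the loads $U$ met by all packets during the game. Summing over rounds gives
$$
\text{recourse}\le10\Phi_0+6n+20S.
$$

With $k$ survivors, each $U$ has conditional mean at most $n/k$. These bounds sum to $O(n\log(n/r))$. For $B>0$ we have $e^{\min\{U,B\}/B}\le1+2U/B$. So Markov's inequality gives, with probability $1-n^{-c}$,
$$
\sum\min\{U,B\}\le O(n\log(n/r))+cB\ln n.\tag{14}
$$

Let $\zeta=\zeta(c)>0$ be a constant chosen below. If $r\le n^{1-\zeta}$, then (14) with $B=n$ finishes the proof. If $r>n^{1-\zeta}$, it suffices to show that with probability $1-O(n^{-c})$ all loads between rounds are at most $\sqrt n$. We can then take $B=2\sqrt n$.

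Put $p=2c+6$ and $F=\sum_i\ell_i^p$. Choose $C_p\ge1$ such that $(u+w)^p\le C_pu^p+\frac54w^p$ for all $u,w\ge0$. Consider a round that deletes a bin of load $x$ and leaves $k\ge5$ bins, and let $w_i$ be the number of balls that bin $i$ receives. Then $\Pr[w_i>0]\le2/k$. For $x\ge2$,
$$
\mathbb E\sum_iw_i^p\le\lceil x/2\rceil^p+\lfloor x/2\rfloor^p+\frac{x^p}k\le\Big(\frac59+\frac15\Big)x^p\le\frac45x^p.
$$
For $x\le1$ the sum equals $x$. In both cases,
$$
\mathbb E[F'\mid\text{past}]\le(1+2C_p/k)F+1.
$$

Initially $\mathbb EF=O(n)$. Take $\zeta=1/(2C_p)$. Then throughout the game,
$$
\mathbb EF=O\big(n(n/r)^{2C_p}\big)=O(n^2).
$$
By Markov's inequality and a union bound over rounds, some load exceeds $\sqrt n$ with probability $O(n^{3-p/2})=O(n^{-c})$. $\blacksquare$

## 5. Scope and open questions

Theorem 1 uses a known bound $m$. We do not know whether the same overload is achievable relative to the largest number of balls present so far, a setting in which [5] obtains logarithmic bounds.

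Theorem 1 also uses fresh choices at each insertion. The results of [3, 4, 6, 8] allow a deleted ball to return with its old choices. In that model, [5] proves a polynomial lower bound on four bins for algorithms that never move balls and ignore their identities. The optimal bound for general algorithms is open.

Finally, we have treated oblivious ball deletions and adaptive bin deletions separately. It is open whether one algorithm can keep a $\log\log n$ gap under both at once.
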